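\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}

\title[Dependence on the $p$-adic analytic tower]{On the dependence of mod $p$ $L^2$-Betti numbers on the $p$-adic analytic tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the mod $p$ $L^2$-Betti numbers of Bergeron, Linnell, L\"uck and Sauer depend on the $p$-adic analytic tower used to define them. For every prime $p$ there is a compact aspherical complex for which the values coming from faithful representations include $0$ and $1$ and are dense in an interval. We also answer their question on free groups: along residual $p$-chains, the normalized dimension of one finitely presented module can converge to any number in an interval, and thus to a transcendental number. The proofs use the non-ordinary locus of a Shimura surface in characteristic $p$.
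\end{abstract}

\maketitle

\section{Introduction and statement of results}

In a residual tower of finite regular covers of a compact space, the normalized rational Betti numbers have limits which are independent of the tower~\cite{Luck}. With coefficients in $\Fp$, the best understood towers come from $p$-adic linear representations. They were studied by Calegari and Emerton~\cite{CE} and by Bergeron, Linnell, L\"uck and Sauer~\cite{BLLS}. In such a tower the limits exist, are rational, and are approached with a power saving. We prove that they nevertheless depend on the representation. This follows from a more general fact: every limit along an arbitrary chain of subgroups also occurs along a residual one.

\subsection{Global setup}
We fix a prime $p$. A \emph{chain} in a group is a descending sequence of normal subgroups of finite index. It is a \emph{$p$-chain} if the indices are powers of $p$, and it is \emph{residual} if its intersection is trivial. We write $F_d$ for the free group of rank $d$, and
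\[
\cK=\ker\bigl(\GL_2(\Z_p)\to \GL_2(\Z/p^2)\bigr).
\]
This is a torsion-free analytic pro-$p$ group. A \emph{finite module} for a closed subgroup of $\cK$ is a finite-dimensional representation with open kernel, over $\Fp$ unless stated otherwise. It has a filtration with trivial quotients.

Let $M$ be a finitely presented left $\Fp[\Lambda]$-module and $U$ a normal subgroup of finite index in the group $\Lambda$. We put
\begin{equation}\label{eq:delta}
\delta(M;U)=\frac{\dim(\Fp\otimes_{\Fp[U]}M)}{[\Lambda:U]}=\frac{\dim\Hom_\Lambda(M,V)}{\dim V},
\end{equation}
where $V$ is any non-zero finitely generated free $\Fp[\Lambda/U]$-module.

\subsection{Mod $p$ $L^2$-Betti numbers of a $p$-adic analytic tower}
Let $X$ be a compact connected CW-complex with fundamental group $\Gamma$, and let $\phi\colon\Gamma\to\GL_n(\Z_p)$ be injective. Let $\Gamma_i$ be the kernel of $\phi$ modulo $p^i$ and $X_i$ the corresponding cover. The $k$-th mod $p$ $L^2$-Betti number is defined in~\cite{BLLS} as a rank over the Iwasawa algebra of the closure of $\phi(\Gamma)$. We denote it by $\beta_k(X,\phi)$. By~\cite[Theorem~1.4]{BLLS},
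\[
\beta_k(X,\phi)=\lim_{i\to\infty}\frac{b_k(X_i;\Fp)}{[\Gamma:\Gamma_i]}.
\]

\begin{thm}\label{T1}
There are a compact aspherical CW-complex $X$, with fundamental group $\Gamma$, and an interval $I\subset[0,1]$ of positive length with the following properties.
\begin{enumerate}
\item There are faithful $p$-adic representations $\phi,\phi'$ of $\Gamma$ with $\beta_3(X,\phi)=1$ and $\beta_3(X,\phi')=0$.
\item The closure of the set $\{\beta_3(X,\phi):\phi\text{ faithful}\}$ contains $I$.
\item Every number in $I$ is the limit of $b_3(\Gamma_i;\Fp)/[\Gamma:\Gamma_i]$ for some residual $p$-chain $(\Gamma_i)$.
\end{enumerate}
\end{thm}

Thus the L\"uck approximation conjecture in characteristic $p$, as stated in~\cite[Conjecture~2]{JS}, fails even among $p$-adic congruence towers. The conjecture holds for amenable groups~\cite{LLS}. Jaikin-Zapirain and Souza~\cite{JS} proved a case of it for subgroups of free-by-$\Z_p$ pro-$p$ groups. Avramidi, Okun and Schreve~\cite{AOS} showed that mod $p$ and rational growth can differ for aspherical complexes. For their right-angled Artin groups, however, the mod $p$ limits are integers that do not depend on the residual chain; see also~\cite{FHL}.

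\subsection{Arbitrary $p$-chains in free groups}
Along a $p$-chain the numbers $\delta(M;U_i)$ decrease, so they converge~\cite[Lemma~4.1]{BLLS}. Question~4.6 of~\cite{BLLS} asks whether the limit can be transcendental for a residual $p$-chain in a free group. It can.

\begin{thm}\label{T2}
There are a finitely generated free group $\Phi$, a finitely presented $\Fp[\Phi]$-module $M$ and an interval $I$ of positive length such that every number in $I$ is the limit of $\delta(M;\Phi_i)$ for some residual $p$-chain $(\Phi_i)$.
\end{thm}

Extension of scalars gives the same statement over every field of characteristic $p$. In characteristic zero, irrational and transcendental $L^2$-Betti numbers were obtained from variants of lamplighter groups~\cite{Austin,Grabowski,PSZ}, and Grabowski and Schick~\cite{GS} carried the method over to finite fields. Those groups have torsion. For free groups the characteristic zero limits are always integers.

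\subsection{From arbitrary chains to residual chains}
Both theorems rest on the following exact formula.

\begin{thm}\label{T3}
Let $N$ be a finitely presented $\Fp[F_d]$-module. There are a finitely generated free subgroup $\Phi\subset\cK$, an epimorphism $\pi\colon\Phi\to F_d$ and a finitely presented $\Fp[\Phi]$-module $\widetilde N$ such that
\[
\delta\bigl(\widetilde N;\cK'\cap\pi^{-1}(U)\bigr)=\delta(N;U)
\]
for every open normal subgroup $\cK'$ of $\cK$ and every normal subgroup $U$ of finite index in $F_d$.
\end{thm}

If $\cK'$ runs through the congruence subgroups and $U$ through any chain, even a constant one, then the subgroups on the left form a residual chain. Behind this formula is an identity in the Iwasawa algebra.

\begin{thm}\label{T4}
The group $\cK$ contains a finitely generated free group $\Phi_0*\langle\sigma\rangle$, with $\sigma\neq1$, such that $\sigma$ is an entry of $B^{-1}$ for some square matrix $B$ over $\Fp[\Phi_0]$ that is invertible over $\Fp[[\cK]]$.
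\end{thm}

So one free generator is a rational function of the others. In particular, the skew field generated by this free group in the Ore localization of $\Fp[[\cK]]$ is not Hughes-free, in contrast to the skew fields in~\cite[Section~4]{BLLS}. Compare the commutative case, where $(1+T)^\alpha$ is transcendental over $\Fp(T)$ for every irrational $\alpha\in\Z_p$~\cite{MP}.

The identity comes from geometry. We find a surface in characteristic $p$ with an ample curve whose components are glued along a graph. Sections of a line bundle on a thickening of the curve are the solutions of a linear system over a free group. The congruence covers of the graph extend to the surface, and a vanishing theorem gives many solutions on them. A cyclic cover of large prime degree does not extend, and it carries no new solutions.

\section{A matrix attached to a Shimura surface}

In this section $k=\overline{\mathbb F}_p$. For a matrix $A$ over $k[F]$ and a $k[F]$-module $V$, we write $\ker(A|V)$ for the space of solutions of $Av=0$ in column vectors over $V$. Given $\chi\colon F\to\Z$ and $\zeta\in k^\times$, let $V_\zeta$ be the twist of $V$ by the character $\gamma\mapsto\zeta^{\chi(\gamma)}$.

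\begin{thm}\label{thm:matrix}
There are a finitely generated non-abelian free subgroup $F\subset\cK$, an epimorphism $\chi\colon F\to\Z$, a prime $\ell\ne p$, an integer $h\geq1$ and a matrix $A$ over $k[F]$ such that, for every finite $\cK$-module $V$ over $k$ and every $\ell$-th root of unity $\zeta$,
\[
\dim_k\ker(A|V_\zeta)=\begin{cases}h\dim_kV&\text{if }\zeta=1,\\ 0&\text{if }\zeta\neq1.\end{cases}
\]
\end{thm}

The next proposition collects the geometric input. It is an instance of Rapoport--Zink uniformization~\cite[Chapter~6]{RZ}, modelled on the supersingular locus of a Hilbert modular surface at an inert prime~\cite{BG}. As in Carayol's work~\cite{Carayol}, a second prime above $p$ supplies an \'etale $p$-adic tower in characteristic $p$. We give the proof, since we need this precise form and allow $p=2$.

\begin{prop}\label{prop:surface}
There are a smooth connected projective surface $Y$ over $k$, an effective ample divisor $D$ on $Y$, a finitely generated non-abelian free subgroup $F\subset\cK$ with closure $G$, an epimorphism $\pi_1^{\text{\'et}}(Y)\to G$, and a connected \'etale $F$-torsor $\widetilde D\to D_{\red}$ such that:
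\begin{enumerate}
\item[(a)] every irreducible component of $\widetilde D$ maps isomorphically onto an irreducible component of $D_{\red}$;
\item[(b)] for every open normal subgroup $G'$ of $G$, the $G/G'$-cover of $Y$ restricts over $D_{\red}$ to $\widetilde D/(F\cap G')$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The moduli space.} Choose a totally real cubic field in which $p=\mathfrak p\mathfrak q$, with $\mathfrak p$ of degree two and $\mathfrak q$ of degree one. Let $K$ be its compositum with an imaginary quadratic field in which $p$ splits, and write $\mathfrak p=w\bar w$ and $\mathfrak q=w'\bar w'$ in $K$. Fix an isomorphism $\mathbb C\cong\mathbb C_p$, so that every archimedean embedding belongs to a prime above $p$. Equip $K^2$ with a diagonal skew-hermitian form whose entries are units at $p$. We choose it indefinite at the two real places belonging to $\mathfrak p$, and definite at the third.

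The associated moduli problem of PEL type classifies, up to prime-to-$p$ isogeny, abelian sixfolds $\cA$ with an action of $\cO_K$, a compatible prime-to-$p$ polarization and a level structure away from $p$. Each of the four embeddings belonging to $w$ or $\bar w$ occurs once in $\operatorname{Lie}\cA$. After exchanging $w'$ and $\bar w'$ if necessary, the embedding belonging to $w'$ does not occur.

For small level the objects have no non-trivial automorphisms, and the problem is represented by a smooth quasi-projective scheme of relative dimension two over the Witt vectors of $k$. The components of its complex fibre are quotients of a product of two discs by arithmetic groups, which act on $H_1(\cA,\Q)\cong K^2$ in the standard way~\cite[\S\S5,~8]{Kottwitz}. The scheme is proper by the valuative criterion; see~\cite[\S5.3.3]{Lan}. Indeed, the rational character group of the toric part of a semistable degeneration is a $K$-vector space, and if it were non-zero then every embedding would occur in $\operatorname{Lie}\cA$. The Hodge line bundle $\omega$ is ample~\cite[Theorem~7.2.4.1]{Lan}.

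Let $\mathcal S$ be a connected component of this scheme and $Y_0$ its special fibre. Then $Y_0$ is a smooth connected projective surface, and $\pi_1^{\text{\'et}}(Y_0)=\pi_1^{\text{\'et}}(\mathcal S)$. The polarization gives
\[
\cA[p^\infty]=H\times H^\vee\times H'\times H'^\vee,\qquad H=\cA[w^\infty],\quad H'=\cA[w'^\infty].
\]
Here $H$ has height four, dimension two and an action of $\cO_{K_w}=\Z_{p^2}$, while $H'$ is \'etale of height two. The Tate module $T$ of $H'$ is a local system on $\mathcal S$. Its monodromy group $G_0\subset\GL_2(\Z_p)$ over $Y_0$ contains the monodromy group over a component of the complex fibre. Hence $G_0$ is not virtually abelian.

\smallskip
\emph{The non-ordinary locus.} Let $D_0\subset Y_0$ be the reduced zero locus of the Hasse invariant, which is a section of $\omega^{p-1}$. It is either $Y_0$ or the support of an ample divisor. In both cases its preimage in any connected finite \'etale cover of $Y_0$ is non-empty and connected~\cite[III.7.9]{Hartshorne}. So $T$ also has monodromy group $G_0$ over $D_0$.

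Because of the action of $\Z_{p^2}$, each slope of $H$ at a geometric point has even multiplicity. Hence $H$ is either ordinary or isoclinic of slope $1/2$, and the second case holds along $D_0$.

\smallskip
\emph{Uniformization.} Fix $o\in D_0(k)$. Consider pairs $(H_1,q)$, where $H_1$ is a $p$-divisible group with a $\Z_{p^2}$-action of the same signature as $H$, and $q\colon H_o\to H_1$ is a $\Z_{p^2}$-linear quasi-isogeny. They are classified by a formal scheme whose underlying reduced scheme $\mathcal M$ is locally of finite type over $k$ and has projective irreducible components~\cite[Theorem~3.25, Proposition~2.32]{RZ}.

Given such a pair, modify $\cA_o$ by $q$ at $w$ and by the inverse of the dual of $q$ at $\bar w$. This defines a morphism $\Theta$ from $\mathcal M$ to the moduli scheme. Let $\widetilde D$ be the connected component of $\mathcal M$ containing $(H_o,\mathrm{id})$. Then $\Theta(\widetilde D)\subset D_0$.

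We claim that $\Theta\colon\widetilde D\to D_0$ is \'etale. Let $m\in\widetilde D(k)$ and $z=\Theta(m)$. By the Serre--Tate theorem, and since $H'$ is \'etale, deforming $\cA_z$ with its structures is the same as deforming $H_z$ with its action. Quasi-isogenies lift uniquely over nilpotent thickenings. Hence the map
\[
R=\widehat\cO_{D_0,z}\longrightarrow\widehat\cO_{\widetilde D,m}
\]
is surjective. Over a reduced henselian local $\Fp$-algebra, any homomorphism between the closed fibres of two isoclinic $p$-divisible groups lifts after multiplication by a power of $p$~\cite[Corollary~3.4]{OZ}. So the quasi-isogeny given by $m$ and its inverse lift to $R$. The lift is unique, and therefore $\Z_{p^2}$-linear. It defines a section $\operatorname{Spec}R\to\widetilde D$ of $\Theta$ through $m$. Thus the displayed map is also injective, which proves the claim.

The image of $\widetilde D$ is open. It is also closed, because each irreducible component of $\widetilde D$ is projective and so maps onto an irreducible component of $D_0$. Hence $\widetilde D\to D_0$ is surjective.

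\smallskip
\emph{The deck group.} Let $\Delta$ be the group of $K$-linear self-quasi-isogenies of $\cA_o$ that preserve the level structure, preserve the polarization up to $\Z_{(p)}^\times$, and induce an automorphism of $H'_o$. It acts on $\mathcal M$ through $H_o$. For $m,m'\in\mathcal M(k)$, the isomorphisms between the objects $\Theta(m)$ and $\Theta(m')$ correspond bijectively to the elements of $\Delta$ carrying $m$ to $m'$. So $\Delta$ acts simply transitively on the non-empty fibres of $\Theta$. It follows that $\widetilde D\to D_0$ is a torsor under the stabilizer $\Delta_0$ of $\widetilde D$.

The universal quasi-isogeny trivializes $T$ over $\widetilde D$. Hence $T|_{D_0}$ is the local system associated with this torsor and the action of $\Delta_0$ on $T_o$. This action is faithful. Indeed, suppose that $\gamma$ acts trivially, and let $\mathcal B\subset\cA_o$ be the image of an integral multiple of $\gamma-1$. Then $\mathcal B[w'^\infty]=0$. This group has height $2\dim\mathcal B/[K:\Q]$, so $\mathcal B=0$.

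As $\widetilde D$ is connected, $\Delta_0$ is thus a dense subgroup of $G_0$. If $D_0=Y_0$, then $\widetilde D$ would be smooth and connected, hence irreducible and projective, and $\Delta_0$ would be finite. Therefore $D_0$ is the support of an ample divisor.

\smallskip
\emph{Passing to a finite cover.} Let $\Omega\subset\widetilde D$ be a finite union of irreducible components that maps onto $D_0$. The set $S=\{\gamma\in\Delta_0:\gamma\Omega\cap\Omega\ne\emptyset\}$ is finite, since $\Omega\times_{D_0}\Omega$ is of finite type. It generates $\Delta_0$, since the translates of $\Omega$ cover the connected scheme $\widetilde D$. Choose $r\geq2$ so large that $F=\ker(\Delta_0\to\GL_2(\Z/p^r))$ meets $S$ only in $1$. Then $F$ is a finitely generated non-abelian subgroup of $\cK$.

Let $Y\to Y_0$ be the connected cover given by the monodromy of $T/p^rT$, and let $D$ be the pull-back of our ample divisor. Then $D_{\red}=\widetilde D/F$, and (b) holds. Each irreducible component of $\widetilde D$ maps to $D_{\red}$ by a morphism that is proper, unramified and injective on $k$-points. This is a closed immersion, which gives (a).

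It remains to see that $F$ is free. The group of $\Z_{p^2}$-linear self-quasi-isogenies of $H_o$ is $\GL_2(\Q_{p^2})$, because $\Q_{p^2}$ splits the quaternion division algebra over $\Q_p$. Only the identity of $F$ maps into the compact open subgroup $\operatorname{Aut}(H_o)$, since the action on $\widetilde D$ is free. So $F$ embeds as a discrete subgroup of $\GL_2(\Q_{p^2})$. The height of $q$ is constant on $\widetilde D$, so the determinants of the elements of $F$ are units. Being torsion-free, $F$ therefore acts freely on the Bruhat--Tits tree and is a free group~\cite[II.1.5]{Serre}.
\end{proof}

Fix these data and any epimorphism $\chi\colon F\to\Z$. A finite-dimensional representation $V$ of $F$ over $k$ with finite image defines a vector bundle on $D_{\red}$. Finite \'etale covers extend uniquely to nilpotent thickenings, so we obtain compatible bundles $\cV$ on all the divisors $nD$. Let $\cE_\zeta$ be the line bundle attached to the character $\zeta^\chi$, which has finite order for every $\zeta\in k^\times$.

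\begin{lem}\label{lem:matrix}
For every line bundle $\cL$ on $Y$ and every $n\geq1$ there is a matrix $A$ over $k[F]$ such that $H^0(nD,\cL\otimes\cV)\cong\ker(A|V)$ for all such $V$.
\end{lem}

\begin{proof}
Write $nD=\sum_Cn_CC$ with distinct irreducible curves $C$. There is an exact sequence
\[
0\to\cO_{nD}\to\bigoplus_C\cO_{n_CC}\to\mathcal Q\to0,
\]
where $\mathcal Q$ has finite length and is supported at the points $z$ that lie on several components. Choose lifts $\widetilde C$ and $\tilde z$ to $\widetilde D$. By (a) they trivialize $\cV$ over $n_CC$ and over every infinitesimal neighbourhood of $z$. For $z\in C$, the two trivializations differ by the element $\gamma_{z,C}\in F$ with $\tilde z\in\gamma_{z,C}\widetilde C$. Hence $H^0(nD,\cL\otimes\cV)$ is the kernel of
\[
\sum_{z\in C}r_{z,C}\otimes\gamma_{z,C}\colon\bigoplus_CH^0(n_CC,\cL)\otimes_kV\longrightarrow\bigoplus_z(\cL\otimes\mathcal Q)_z\otimes_kV.
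\]
The $r_{z,C}$ are the natural maps between finite-dimensional vector spaces, and they do not depend on $V$.
\end{proof}

We shall use that, for every line bundle $\mathcal N$ on $Y$,
\begin{equation}\label{eq:ESZ}
H^0(Y,\mathcal N(-nD))=H^1(Y,\mathcal N(-nD))=0\qquad\text{for all large }n,
\end{equation}
see~\cite[III.7.8]{Hartshorne}. In particular $H^0(Y,\mathcal N)=H^0(nD,\mathcal N)$ for all large $n$.

\begin{lem}\label{lem:twist}
Let $\cL$ be a line bundle on $Y$. For all but finitely many $\zeta\in k^\times$, we have $H^0(nD,\cL\otimes\cE_\zeta)=0$ when $n$ is sufficiently large.
\end{lem}

\begin{proof}
Call $\zeta$ exceptional if $\cE_\zeta|_{D_{\red}}$ is the restriction of a torsion line bundle on $Y$. The torsor $\widetilde D$ and $\chi$ define a homomorphism of group schemes $\mathbb G_m\to\Pic_{D_{\red}}$, $\zeta\mapsto\cE_\zeta$. It is injective on $k$-points, because every regular function on $\widetilde D$ is constant. Torsion line bundles on $Y$ lie in $\Pic^\tau_Y$, which is proper over $k$. Its image in $\Pic_{D_{\red}}$ is therefore a closed subgroup that is proper over $k$. Such a group receives no non-trivial homomorphism from $\mathbb G_m$. Hence only finitely many $\zeta$ are exceptional.

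Now suppose that $H^0(nD,\cL\otimes\cE_\zeta)\neq0$ for infinitely many $n$. We show that $\zeta$ is exceptional. The kernel of restriction from $(n+1)D$ to $nD$ is $H^0(D,\cL(-nD)\otimes\cE_\zeta)$. It vanishes for large $n$, since $D$ is a Cohen--Macaulay curve on which $\cO(D)$ is ample. So our finite-dimensional spaces eventually form a decreasing sequence, which stabilizes. We obtain a non-zero section $s$ of $\cL\otimes\cE_\zeta$ on the formal completion $\widehat Y$ of $Y$ along $D$.

Let $m$ be the order of $\zeta$. By~\eqref{eq:ESZ}, $s^m$ is the restriction of a section $u$ of $\cL^m$ on $Y$. For each $z\in D(k)$, the section $u$ is an $m$-th power times a unit in the factorial ring $\widehat\cO_{Y,z}$. It is non-zero because $s$ is. Every irreducible curve on $Y$ meets the ample divisor $D$. In $\widehat\cO_{Y,z}$, local equations of irreducible curves remain squarefree and pairwise coprime. It follows that $\operatorname{div}(u)=mZ$ for an effective divisor $Z$.

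If $c$ is a local equation of $Z$, then locally on $\widehat Y$ the section $s^m$ is $c^m$ times a unit. The coordinate rings of $\widehat Y$ are regular, hence normal, so $s$ is $c$ times a unit. Thus $s$ trivializes $\cL(-Z)\otimes\cE_\zeta$. In other words, $\cE_\zeta$ is the restriction of $\cL^{-1}(Z)$, and the $m$-th power of this bundle is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Choose $\cL$ with $h=\dim H^0(Y,\cL)\geq1$ and $H^1(Y,\cL)=0$. Choose a prime $\ell\neq p$ such that Lemma~\ref{lem:twist} applies to all primitive $\ell$-th roots of unity. Then choose one $n$ for which the vanishing in that lemma holds for all these roots, and for which~\eqref{eq:ESZ} holds with $\mathcal N=\cL$. Let $A$ be the matrix of Lemma~\ref{lem:matrix}.

Let $V$ be a finite $\cK$-module over $k$. If $\zeta\ne1$, then $V_\zeta$ is an iterated extension of copies of $k_\zeta$, and $\ker(A|k_\zeta)=0$. So $\ker(A|V_\zeta)=0$.

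For $\zeta=1$, property (b) shows that $\cV$ extends to a bundle on $Y$ which is an iterated extension of $\dim V$ copies of $\cO_Y$. By induction along this filtration, $H^0(Y,\cL\otimes\cV)$ has dimension $h\dim V$, and $\cL(-nD)\otimes\cV$ has no cohomology in degrees $0$ and $1$. Hence $\ker(A|V)\cong H^0(nD,\cL\otimes\cV)=H^0(Y,\cL\otimes\cV)$ has dimension $h\dim V$.
\end{proof}

\section{Proof of Theorems~\ref{T3} and~\ref{T4}}

The following lemma will be used here and in Section~\ref{sec:aspherical}. It extends the familiar leading coefficient argument for free products of linear groups; compare~\cite{Shalen}. For a graph $L$, let $A_L$ be the right-angled Artin group with generators $t_v$, indexed by the vertices, in which generators at adjacent vertices commute.

\begin{lem}\label{lem:transvections}
Let $c$ be a colouring of the vertices of $L$ by $1,\dots,m$ in which adjacent vertices have different colours. Let $E$ be a finite-dimensional vector space over a field of characteristic zero. Let $e_v\in E$ and $\xi_v\in E^*$ be non-zero, and suppose that $\xi_v(e_w)=0$ if and only if $v,w$ are equal or adjacent. Then
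\[
t_v\mapsto1+z_{c(v)}\,e_v\xi_v
\]
defines a representation of $A_L$ over the polynomial ring in $z_1,\dots,z_m$, and the image of every non-trivial element is non-constant.
\end{lem}

\begin{proof}
The relations hold, and $t_v^n$ maps to $1+nz_{c(v)}e_v\xi_v$. Write a non-trivial element as $t_{v_1}^{n_1}\cdots t_{v_r}^{n_r}$ with $r$ minimal. Put $i\to j$ if $i<j$ and $v_i,v_j$ are neither equal nor adjacent, and consider the partial order that this relation generates. Any two indices $i<j$ of the same colour are comparable. This is clear if $v_i\ne v_j$. If $v_i=v_j$, then minimality gives an index $l$ with $i\to l\to j$.

When we expand the product of matrices, the non-zero terms correspond to the sequences $i_1\to\dots\to i_s$. Each contributes a non-zero matrix times the product of the variables of its colours. Form a totally ordered set $S$ by taking all indices of colour $1$, then all indices of colour $2$ that are comparable with those already taken, and so on. Among totally ordered sets of indices, $S$ is the only one whose monomial is lexicographically largest. It is maximal under inclusion, so its consecutive elements are related by $\to$. The monomial of $S$ therefore occurs with a non-zero coefficient.
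\end{proof}

Let $\Lambda\subset\cK$ be finitely generated and $g\in\cK$. We say that $\Lambda$ \emph{defines} $g$ if there are a finitely presented $\Fp[\Lambda]$-module $M$ and elements $x,y\in M$ such that, for every finite $\cK$-module $V$, the map $f\mapsto(f(x),f(y))$ is a bijection
\begin{equation}\label{eq:graph}
\Hom_\Lambda(M,V)\longrightarrow\{(v,gv):v\in V\}.
\end{equation}
By induction of modules, any larger finitely generated group then defines $g$ as well. If $\Lambda$ defines $g$ and $g'$, by means of $(M,x,y)$ and $(M',x',y')$, then it defines $gg'$ by means of $\bigl((M\oplus M')/\langle x-y'\rangle,x',y\bigr)$.

\begin{lem}\label{lem:define}
In the notation of Theorem~\ref{thm:matrix}, the group $F'=\chi^{-1}(\ell\Z)$ defines every element $\tau$ of $F$.
\end{lem}

\begin{proof}
The coefficients of $A$ lie in a finite field $k_0$. Let $M_0$ be the $k_0[F]$-module whose relations are the rows of $A$. We regard it as a finitely presented $\Fp[F]$-module. Let $V$ be a finite $\cK$-module and put $W=k\otimes V$. For $\Lambda=F$ or $F'$, the trace form of $k_0$ and extension of scalars give
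\[
\dim_{\Fp}\Hom_\Lambda(M_0,V)=[k_0:\Fp]\cdot\dim_k\Hom_{k[\Lambda]}(k\otimes_{k_0}M_0,W).
\]
Coinducing $W$ from $F'$ to $F$ gives $\bigoplus_{\zeta^\ell=1}W_\zeta$. By Theorem~\ref{thm:matrix}, the displayed dimension thus equals $r\dim V$ for both groups, where $r=h[k_0:\Fp]$. Consequently every $F'$-equivariant map $M_0\to V$ is $F$-equivariant.

Taking $V=\Fp$ shows that the space of $F$-coinvariants of $M_0$ has dimension $r$. Lift a basis of it to $x_1,\dots,x_r\in M_0$. Evaluation at these elements maps $\Hom_F(M_0,V)$ injectively to $V^r$, since a non-zero submodule of $V$ has non-zero coinvariants. By counting dimensions, it is bijective. Now let $M$ be the quotient of $M_0$ by the $\Fp[F']$-submodule generated by $x_2,\dots,x_r$, and let $x,y$ be the images of $x_1$ and $\tau x_1$.
\end{proof}

\begin{prop}\label{prop:free}
For every $d\geq1$, the group $\cK$ contains a finitely generated free group $\Phi=\Phi_0*\langle\sigma_1\rangle*\dots*\langle\sigma_d\rangle$, with all $\sigma_a\ne1$, such that $\Phi_0$ defines each $\sigma_a$.
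\end{prop}

\begin{proof}
The group $F$ has trivial centre, so it contains no scalar other than $1$. Choose a non-zero $e\in\Z_p^2$ that is not an eigenvector of any non-trivial element of $F$, and a non-zero integral linear form $\xi$ with $\xi(e)=0$. Choose $z\in p^2\Z_p$ transcendental over the countable field generated by the entries of $F$, $e$ and $\xi$. Apply Lemma~\ref{lem:transvections} to the graph with vertex set $F$ and no edges, with $e_\gamma=\gamma e$ and $\xi_\gamma=\xi\gamma^{-1}$. It shows that $F$ and $t=1+ze\xi$ generate $F*\Z$ in $\cK$. So the conjugates $t^jFt^{-j}$, for $1\le j\le2d$, generate their free product.

Choose $\tau\in F\setminus F'$, and put $F'_j=t^jF't^{-j}$ and $\tau_j=t^j\tau t^{-j}$. Let $\Phi_0$ be the free product of the $F'_j$, and let $\sigma_a=\tau_{2a-1}\tau_{2a}$. By Lemma~\ref{lem:define} and conjugation, $\Phi_0$ defines each $\tau_j$, and hence each $\sigma_a$.

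It remains to check that $F'_1$, $F'_2$ and $\sigma_1$ generate $F'_1*F'_2*\Z$; the other pairs are treated in the same way. Realize $F*F$ as the fundamental group of two roses joined by an edge. Take the cover of each rose that corresponds to $F'$, and join the two base points by an edge. Add a second edge from the endpoint of the lift of $\tau$ in the first cover to the endpoint of the lift of $\tau^{-1}$ in the second. Since $\tau\notin F'$, the resulting graph immerses in the original one, so its fundamental group injects. The loop through the two new edges represents $\tau_1\tau_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $g_1,\dots,g_d$ be a basis of $F_d$, and take $\Phi$ from Proposition~\ref{prop:free}. Define $\pi$ by $\pi(\Phi_0)=1$ and $\pi(\sigma_a)=g_a$. Let $(M_a,x_a,y_a)$ be data by which $\Phi_0$ defines $\sigma_a$.

After adding generators, we may assume that $N$ has a finite presentation in which every relation is either an $\Fp$-linear relation among the generators or has the form $n'=g_an$ for two generators $n,n'$. To construct $\widetilde N$, keep the generators and the linear relations. Replace each relation $n'=g_an$ by a new copy of $\Fp[\Phi]\otimes_{\Fp[\Phi_0]}M_a$, together with the two relations
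\[
x_a=n',\qquad y_a=\sigma_an.
\]

Put $V=\Fp[\cK/\cK'\times F_d/U]$. Let $\gamma\in\Phi$ act on $V$ by $(\gamma,\pi(\gamma))$, and let $F_d$ act through the second factor. Then $\Phi_0$ acts through the first factor. Prescribe values $f(n)\in V$ on the generators of $N$. By~\eqref{eq:graph}, they extend over the copy attached to $n'=g_an$ if and only if
\[
(\sigma_a,g_a)f(n)=(\sigma_a,1)f(n'),
\]
and the extension is then unique. This equation says that $f(n')=g_af(n)$. Therefore $\Hom_\Phi(\widetilde N,V)\cong\Hom_{F_d}(N,V)$. The module $V$ is free over the group algebra of $\Phi/(\cK'\cap\pi^{-1}(U))$, and also over that of $F_d/U$. The theorem now follows from~\eqref{eq:delta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Take $d=1$ in Proposition~\ref{prop:free}, and let $(M,x,y)$ define $\sigma=\sigma_1$. Choose generators $x,m_1,\dots,m_r$ of $M$ with $m_1=y$, and write the relations as $Cm=bx$. A homomorphism $M\to\Fp$ that kills $x$ is zero, so the augmentation of $C$ has rank $r$. Keep only $r$ of the relations, chosen so that the augmentation of $C$ is invertible. Then $C$ is invertible over the local ring $\Fp[[\cK]]$. Apply~\eqref{eq:graph} to $V=\Fp[\cK/\cK']$ and $v=1$, for all open normal $\cK'$. This shows that the first entry of $C^{-1}b$ is $\sigma$. So we may take $B=\left(\begin{smallmatrix}C&-b\\0&1\end{smallmatrix}\right)$.
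\end{proof}

\section{Limits along arbitrary $p$-chains}

We now need an example for chains that are not required to be residual. We use the relation between lamplighter groups and percolation~\cite{DS,LNW}, and Austin's idea of varying the group in an uncountable family~\cite{Austin}. The group algebra of a finite $p$-group over $\Fp$ has no non-trivial idempotents, so nilpotent elements will play the part of the usual lamp projections.

Denote a basis of $F_{10}$ by $a_1,a_2,b,b'$ and $u_r,v_r,v'_r$ for $r=1,2$. Let $N$ be the quotient of $\Fp[F_{10}]$ by the left ideal generated by
\begin{equation}\label{eq:N}
\begin{gathered}
(u_1-1)(a_1-1),\qquad(u_2-1)(a_2-1),\\
(v_1-1)(v_2-1)(b-1),\qquad(v'_1-1)(v'_2-1)(b'-1).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:interval}
There is an interval $I\subset[0,1]$ of positive length such that every number in $I$ is the limit of $\delta(N;U_j)$ for some $p$-chain $(U_j)$ in $F_{10}$.
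\end{prop}

\begin{proof}
\emph{The chains.} Let $Z\subset\Z^2$ be closed in the $p$-adic topology of $\Z^2$, and put $C_j=(\Z/p^j)^2$. Consider the free associative $\Fp$-algebra on variables $Y_c,Y'_c$ with $c\in C_j$. Divide it by the squares of the variables, by all monomials of degree greater than $j$, and by the commutators $[Y_c,Y'_{c'}]$ for which $c'-c$ lies in the image of $Z$. In the quotient, the units $b_c=1+Y_c$ and $b'_c=1+Y'_c$ have order $p$ and generate a finite $p$-group $B_j$.

Let $E_j$ be the elementary abelian $p$-group with basis $u_{r,n},v_{r,n},v'_{r,n}$, where $r=1,2$ and $n\in\Z/p^j$. We call these basis elements lamps. An element $c=(c_1,c_2)$ of $C_j$ acts on $B_j$ by translating the indices, and on $E_j$ by adding $c_r$ to $n$. Put $P_j=(E_j\times B_j)\rtimes C_j$.

Map $F_{10}$ onto $P_j$ by sending $a_1,a_2$ to the standard generators $\epsilon_1,\epsilon_2$ of $C_j$, and every other generator to the element of the same name with index $0$. Reduction of indices gives compatible maps $P_{j+1}\to P_j$. So the kernels $U_j$ form a $p$-chain.

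\smallskip
\emph{The equations.} Write $f\in\Fp[P_j]$ as $\sum_{c\in C_j}c^{-1}f_c$ with $f_c\in\Fp[E_j\times B_j]$. The elements~\eqref{eq:N} kill $f$ if and only if, for all $c$ and $r$,
\begin{gather*}
(u_{r,c_r}-1)(f_{c+\epsilon_r}-f_c)=0,\\
(v_{1,c_1}-1)(v_{2,c_2}-1)(b_c-1)f_c=0,\qquad(v'_{1,c_1}-1)(v'_{2,c_2}-1)(b'_c-1)f_c=0.
\end{gather*}
The algebra $\Fp[E_j]$ has a basis of monomials $\prod_w(w-1)^{e(w)}$, where $w$ runs through the lamps and $0\leq e(w)<p$. Say that $w$ is \emph{on} in a monomial if $e(w)<p-1$. Multiplication by $w-1$ kills the monomials in which $w$ is off, and sends the others to distinct monomials. So the system splits into one system over $\Fp[B_j]$ for each monomial. In it, each equation is imposed exactly when the lamps occurring in that equation are on. In a uniformly random monomial the lamps are on independently, with probability $\theta=1-1/p$.

Outside an event whose probability tends to zero, the lamps $u_{r,n}$ that are off cut $C_j$ into rectangles $R_1\times R_2$, and $f_c$ must be constant on each rectangle. Let $S_r$ and $S'_r$ be the sets of $n\in R_r$ for which $v_{r,n}$, respectively $v'_{r,n}$, is on. Put $S=S_1\times S_2$ and $S'=S'_1\times S'_2$. The constant value must be fixed by
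\[
B_j(S,S')=\langle b_c,\,b'_{c'}:c\in S,\ c'\in S'\rangle,
\]
and there is no other condition. So the rectangle contributes $|B_j|/|B_j(S,S')|$ to the dimension of the solution space.

\smallskip
\emph{The limit.} For $m<p^j$, a given point of $\Z/p^j$ is the left end of an arc $R_r$ with $m$ points with probability $(1-\theta)^2\theta^{m-1}$. By~\eqref{eq:delta} and dominated convergence, $\delta(N;U_j)$ tends to
\[
\lambda(Z)=\sum_{m_1,m_2\geq1}(1-\theta)^4\theta^{m_1+m_2-2}\;\mathbb E\Bigl[\lim_{j\to\infty}|B_j(S,S')|^{-1}\Bigr].
\]
Here $S_r$ and $S'_r$ are independent random subsets of $\{0,\dots,m_r-1\}$ of density $\theta$.

Suppose that $|S|\geq2$, or $|S'|\geq2$, or that $S=\{c\}$ and $S'=\{c'\}$ with $c'-c\notin Z$. Since $Z$ is closed, for large $j$ the group $B_j(S,S')$ involves two distinct variables $Y,Y'$ with no commutation relation between them. Set all other variables equal to zero. Then $(Y+Y'+YY')^m\ne0$ for $m\leq j$, so $(1+Y)(1+Y')$ has order greater than $j$. The limit inside the expectation is therefore $0$. In all remaining cases $B_j(S,S')$ is elementary abelian of order $p^{|S|+|S'|}$.

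It follows that $Z$ matters only when $S$ and $S'$ are both singletons. With $\kappa=\theta(1-\theta)^2$, we get
\[
\lambda(Z)=\lambda(\emptyset)+p^{-2}\sum_{c\in Z}\nu(c_1)\nu(c_2),
\]
where
\[
\nu(n)=\theta^2(1-\theta)^2\sum_{m>|n|}(m-|n|)\kappa^{m-1}=\nu(0)\kappa^{|n|}.
\]
Thus $\lambda(Z)$ is a non-constant affine function of $\sum_{c\in Z}\kappa^{|c|}$, where $|c|=|c_1|+|c_2|$.

\smallskip
\emph{The choice of $Z$.} Enumerate $\Z^2$ as $z_1,z_2,\dots$, and choose powers $q_i$ of $p$ with $q_i\geq6\cdot2^i$ and $q_i\geq2|z_i|$. Let $Z_0$ be what remains of $\Z_{\geq0}^2$ after removing all the sets $(z_i+q_i\Z^2)\setminus\{z_i\}$. Each point of $\Z^2$ has a neighbourhood containing no other point of $Z_0$. So every subset of $Z_0$ is closed.

From the $n+1$ points of $\Z_{\geq0}^2$ with $|c|=n$, the $i$-th set removes none if $n<q_i/2$, and at most $n/q_i+1\leq3n/q_i$ otherwise. Hence more than $n/2$ of these points lie in $Z_0$. Fix an integer $n_0\geq2/\kappa$. Every $t\in[0,\kappa^{n_0}]$ has a greedy expansion $t=\sum_{n\geq n_0}d_n\kappa^n$ with integers $0\leq d_n\leq1/\kappa$. Form $Z$ by taking $d_n$ points of $Z_0$ with $|c|=n$, for each $n\geq n_0$. Then $\sum_{c\in Z}\kappa^{|c|}=t$.
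\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Apply Theorem~\ref{T3} to $N$ and put $M=\widetilde N$. Let $\cK_i$ be the kernel of reduction modulo $p^i$ on $\cK$. If $(U_i)$ is a $p$-chain from Proposition~\ref{prop:interval}, then the groups $\Phi_i=\cK_i\cap\pi^{-1}(U_i)$ form a residual $p$-chain in $\Phi$, and $\delta(M;\Phi_i)=\delta(N;U_i)$.
\end{proof}

\section{Aspherical complexes}\label{sec:aspherical}

To turn modules into Betti numbers of groups, we use an equivariant form of the computation for right-angled Artin groups in~\cite{DL,AOS}.

\begin{prop}\label{prop:aspherical}
Let $N$ be a finitely presented $\Fp[F_d]$-module. There are a group $\Gamma$ with a compact classifying space, an epimorphism $\bar\pi\colon\Gamma\to F_d$, an injective homomorphism $\phi\colon\Gamma\to\GL_n(\Z_p)$ that is trivial modulo $p^2$, and numbers $\varepsilon_i\to0$ with the following property. If $\Gamma_i$ is the kernel of $\phi$ modulo $p^i$ and $U$ is any normal subgroup of finite index in $F_d$, then $\Gamma'=\Gamma_i\cap\bar\pi^{-1}(U)$ satisfies
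\[
\left|\frac{b_3(\Gamma';\Fp)}{[\Gamma:\Gamma']}-\delta(N;U)\right|\leq\varepsilon_i.
\]
\end{prop}

\begin{proof}
\emph{The group.} Take $\Phi,\pi,\widetilde N$ from Theorem~\ref{T3}. Form the wedge of a rose for $\Phi$ with one $2$-sphere for each generator of $\widetilde N$. Attach $3$-cells according to a lift of the relation matrix to $\Z[\Phi]$. Let $X_0$ be a finite flag simplicial complex homotopy equivalent to the result. Then
\begin{equation}\label{eq:H2}
H_2(X_0;V)=V\otimes_{\Fp[\Phi]}\widetilde N
\end{equation}
for every right $\Fp[\Phi]$-module $V$.

The universal cover $L$ of $X_0$ is a flag complex. Put $\Gamma=A_L\rtimes\Phi$, and let $\bar\pi$ be the projection to $\Phi$ followed by $\pi$. The group $\Gamma$ acts on the universal cover $\Sigma$ of the Salvetti complex of $A_L$, which is contractible. There is one orbit of vertices, with stabilizer $\Phi$. For $r\geq1$ the $r$-cubes have trivial stabilizers, and their orbits correspond to the $(r-1)$-simplices of $X_0$. The action is cocompact and all stabilizers have compact classifying spaces, so $\Gamma$ has one too~\cite[Theorem~7.3.4]{Geoghegan}.

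\smallskip
\emph{The representation.} Let $v_1,\dots,v_m$ represent the $\Phi$-orbits of vertices of $L$, and colour each vertex by its orbit. Adjacent vertices have different colours. Let $S_{ab}$ be the finite set of $\gamma\in\Phi$ for which $\gamma v_b$ is equal or adjacent to $v_a$. Choose a linear form $\mu\colon M_2(\Z_p)\to\Z_p$ that is injective on the countable set $\Phi$, and put
\[
f_{ab}(g)=\prod_{\gamma\in S_{ab}}(\mu(g)-\mu(\gamma)).
\]
The zero set of $f_{ab}$ in $\Phi$ is exactly $S_{ab}$.

Let $P$ be the $\Z_p$-module of polynomials in the four matrix entries, of degree at most the largest degree of the $f_{ab}$. The group $\cK$ acts faithfully and continuously on $E=P^m$ by right translation, and it acts trivially modulo $p^2$. Define
\[
e_{v_b}=(f_{1b},\dots,f_{mb})\in E,\qquad\xi_{v_a}(f_1,\dots,f_m)=f_a(1),
\]
and extend these to all vertices equivariantly. Then $\xi_{v_a}(e_{\gamma v_b})=f_{ab}(\gamma)$, so Lemma~\ref{lem:transvections} applies. Choose $z_1,\dots,z_m\in p^2\Z_p$ algebraically independent over the countable field generated by the coefficients used so far. Together with the action of $\Phi$ on $E$, the lemma gives a faithful representation $\phi$ of $\Gamma$. By construction $\Gamma_i\cap\Phi=\cK'\cap\Phi$ for an open normal subgroup $\cK'$ of $\cK$.

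\smallskip
\emph{The homology.} Let $V=\Fp[\Gamma/\Gamma']$. In the spectral sequence for the action on $\Sigma$, the only term outside the bottom row is $H_1(\Phi;V)$, in bidegree $(0,1)$. Hence
\[
H_3(\Gamma';\Fp)=H_3(\Gamma;V)=H_3(V\otimes_\Gamma C_*(\Sigma)).
\]
For $r\geq1$ we have $V\otimes_\Gamma C_r(\Sigma)=V\otimes_\Phi C_{r-1}(L)$. For $r\geq2$ the differential is
\[
x\otimes[w_0,\dots,w_{r-1}]\longmapsto\sum_j(-1)^j\,x(t_{w_j}-1)\otimes[w_0,\dots,\widehat{w_j},\dots,w_{r-1}].
\]
So $x\otimes s\mapsto x\prod_{w\in s}(t_w-1)\otimes s$ is a chain map, in positive degrees, to the simplicial chain complex $V\otimes_\Phi C_{*-1}(L)$.

Let $o_i$ be the least order of a generator $t_w$ in $\Gamma/\Gamma_i$. There are finitely many conjugacy classes of generators and $\phi$ is faithful, so $o_i\to\infty$. Multiplication by $t_w-1$ on $V$ has kernel and cokernel of dimension at most $\dim V/o_i$. The kernel and cokernel of our chain map therefore have dimension $O(\dim V/o_i)$, with a constant depending only on $X_0$. Thus
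\[
b_3(\Gamma';\Fp)=\dim H_2(X_0;V)+O(\dim V/o_i).
\]
By~\eqref{eq:H2} and Theorem~\ref{T3}, the first term divided by $\dim V$ equals $\delta(\widetilde N;\cK'\cap\pi^{-1}(U))=\delta(N;U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Apply Proposition~\ref{prop:aspherical} to the module $N$ given by~\eqref{eq:N}. Let $X$ be a compact classifying space of $\Gamma$, and let $I$ be the interval of Proposition~\ref{prop:interval}.

The elements~\eqref{eq:N} lie in the augmentation ideal, so $\delta(N;F_{10})=1$ and $\beta_3(X,\phi)=1$. Let $\psi\colon F_{10}\to\Z$ send every generator to $1$, and put
\[
\phi'=\phi\oplus\begin{pmatrix}1&\psi\circ\bar\pi\\0&1\end{pmatrix}.
\]
Its congruence subgroups are $\Gamma_i\cap\bar\pi^{-1}(U_i)$ with $U_i=\psi^{-1}(p^i\Z)$. The first relation in~\eqref{eq:N} gives $\delta(N;U_i)\leq2p^{-i}$. Hence $\beta_3(X,\phi')=0$, which proves (1).

For a normal subgroup $U$ of finite index in $F_{10}$, let $\phi_U$ be the sum of $\phi$ and the regular permutation representation of $F_{10}/U$. Its congruence subgroups are $\Gamma_i\cap\bar\pi^{-1}(U)$, so $\beta_3(X,\phi_U)=\delta(N;U)$. Now (2) follows from Proposition~\ref{prop:interval}. Finally, if $(U_i)$ is a chain from that proposition, then $\Gamma_i\cap\bar\pi^{-1}(U_i)$ is a residual $p$-chain in $\Gamma$ with the same limit. This proves (3).
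\end{proof}

Our construction does not decide whether $\beta_1(X,\phi)$ can depend on the faithful representation $\phi$. Nor does it produce manifolds. In particular, it leaves open whether $\beta_1(X,\phi)$ vanishes for every closed hyperbolic $3$-manifold $X$ and every faithful $\phi$, which is the setting of~\cite{CE}.

\end{document}
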